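\documentclass{amsart}
\usepackage{amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lop}{\mathcal{L}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Mlog}{M_{\log}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dist}[1]{\|#1\|_{\mathbb{T}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Mixing of Axiom A flows with a resonance-free strip]{The optimal rate of mixing for Axiom A flows with a resonance-free strip}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pollicott (1985) showed that exponential mixing of an Axiom A flow forces its zeta function to have a pole-free strip. We prove that the converse is false, and we determine what is true instead. A pole-free strip implies that correlations of H\"older observables decay like $\exp(-c\sqrt{t\log t})$. This holds for every equilibrium state and needs no bound on the transfer operators. The rate is optimal, already for $C^\infty$ flows in dimension three, $C^\infty$ observables and the measure of maximal entropy. The proof of the decay estimate is a Tauberian argument in which the region of analytic continuation and the growth bound are treated as separate data. As an application we show that a power saving in the prime orbit theorem does not imply exponential mixing.
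\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The speed of mixing of hyperbolic flows has been studied since the work of Bowen and Ruelle \cite{BoRu75}. It can fail to be exponential \cite{Ru83} and can even be arbitrarily slow \cite{Po85}. Under geometric assumptions it is stretched exponential \cite{Ch98,Zh24} or exponential \cite{Do98a,Li04,NoZw15,TsZh23}. We refer to \cite{PaPo90} and \cite{Zw17} for background.

Let $\phi_t$ be a $C^2$ Axiom A flow and $\Lambda$ a basic set which is neither a fixed point nor a single closed orbit. Let $V:\Lambda\to\R$ be H\"older continuous, with pressure $P$ and equilibrium state $\mu$. The correlation function of two observables and the zeta function are
\begin{align*}
 \rho_{f,g}(t)&=\int f\cdot (g\circ\phi_t)\,d\mu-\int f\,d\mu\int g\,d\mu,\\
 \zeta_V(s)&=\prod_\gamma\Bigl(1-e^{\int_\gamma V-(P+s)\lambda(\gamma)}\Bigr)^{-1},\qquad \Re s>0.
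\end{align*}
Here $\gamma$ runs through the prime closed orbits in $\Lambda$ and $\lambda(\gamma)$ is the period. If $V=0$, then $P$ is the topological entropy $h$, the measure $\mu$ is the measure of maximal entropy, and $\zeta_0(s-h)$ is the Ruelle zeta function of $\Lambda$.

Pollicott \cite{Po85} and Ruelle \cite{Ru87} continued the Laplace transform of $\rho_{f,g}$ meromorphically across the imaginary axis and related its poles, the \emph{resonances}, to the poles of $\zeta_V$. In particular Pollicott showed that exponential mixing implies the following condition.
\begin{itemize}
 \item[(G)] For some $\delta>0$, $\zeta_V$ extends analytically to $\{\Re s>-\delta\}\setminus\{0\}$.
\end{itemize}
Under (G) the Laplace transforms of the correlation functions extend analytically to a strip. To deduce exponential decay one also has to control their growth there. The known arguments do this with a polynomial bound on a resolvent, which is proved together with (G) by exploiting the geometry of the flow; see \cite{Do98a,Li04,NoZw15,GLP13} and the discussion in \cite{Zw17}. To our knowledge it has remained open whether the extra bound is needed, that is, \emph{whether a resonance-free strip implies exponential mixing}. The best conclusion that we could draw from (G) alone by earlier results is superpolynomial decay for smooth observables, through Dolgopyat's characterization of rapid mixing \cite{Do98b}.

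We answer this question in the negative and find the optimal substitute.

\begin{thm}\label{thm:intro}
{\rm(i)} Assume {\rm(G)}. For every $\alpha\in(0,1]$ there is $c>0$ such that all $\alpha$-H\"older functions $f,g$ on $\Lambda$ satisfy
\[
 \rho_{f,g}(t)=O\bigl(e^{-c\sqrt{t\log t}}\bigr),\qquad t\to\infty.
\]
{\rm(ii)} Let $\omega:\R_+\to(0,\infty)$ be non-decreasing and unbounded. There are a $C^\infty$ Axiom A flow on a closed three-manifold, a basic set satisfying {\rm(G)} for $V=0$, and $C^\infty$ functions $f,g$ such that, for the measure of maximal entropy,
\[
 \limsup_{t\to\infty}\,|\rho_{f,g}(t)|\,e^{\omega(t)\sqrt{t\log t}}=\infty .
\]
\end{thm}

Taking $\omega(t)=\log(e+t)$ in (ii) gives a flow with a resonance-free strip which does not mix exponentially. Its basic set is a suspended horseshoe. No mixing $C^\infty$ Anosov flow in dimension three behaves in this way, by \cite{TsZh23}.

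Our approach comes from a Tauberian theorem of Stahn \cite{St17}. There the Laplace transform of a function extends to a region $\Re s>-1/M(|\Im s|)$ and is bounded by $K(|\Im s|)$, where $K$ may be enormously larger than $M$. The decay rate is then governed by the inverse function of, roughly, $M\log K$. It is also observed in \cite{St17} that the widest available region need not give the best rate. We prove that in a pole-free strip of width $\eta$ the resolvent of the transfer operator obeys, up to height $R$, an a priori bound of the form $K=R^C\exp(CR^{C\eta})$. Thus
\[
 M\log K\approx\eta^{-1}\bigl(\log R+R^{C\eta}\bigr).
\]
This is smallest for $\eta\approx\log\log R/\log R$, where it is of order $(\log R)^2/\log\log R$. Inverting this function gives the rate in (i).

The a priori bound uses the approximation of transfer operators by locally constant functions, as in \cite{Po86,Ha90}, and the classical Fredholm--Hadamard estimates. Combining an exponential bound with a maximum principle is familiar from scattering theory; see Tang and Zworski \cite{TaZw98} and Bony and Petkov \cite{BoPe06}. The optimality examples of Borichev and Tomilov \cite{BoTo10} and of \cite{St17} imitate long Jordan blocks. For (ii) we produce a similar transient with a positive roof function. We do so by a counter made of markers, together with a pairing of orbits in the spirit of \cite{Do98a}.

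In Section \ref{sec:main} we prove a decay theorem for general pole-free regions, which contains (i). Section \ref{sec:opt} is devoted to (ii). In Section \ref{sec:app} we count the closed orbits of the flows constructed there.

\textbf{Notation:} We write $\R_+=[0,\infty)$ and $a\vee b=\max\{a,b\}$, and $\dist{x}$ is the distance from $x\in\R$ to $\Z$. The letters $C,c$ denote positive constants which may change from line to line. The shift is $\sigma$, and $[w]$ is the cylinder set of a word $w$. Birkhoff sums are written $r_n=r+r\circ\sigma+\dots+r\circ\sigma^{n-1}$, with $r_0=0$ and $r_{-n}=-r_n\circ\sigma^{-n}$.


\section{The main result}\label{sec:main}

In this section $\phi_t,\Lambda,V$ and $\mu$ are as in the introduction.

\begin{thm}\label{thm:main}
Let $M:\R_+\to(0,\infty)$ be continuous and non-decreasing, and assume that for some $\beta>0$
\begin{equation}\label{eq:M}
 \frac{\log R}{\log\log R}=O(M(R))\quad\text{and}\quad M(R)=O(R^\beta),\qquad R\to\infty.
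\end{equation}
Suppose that $\zeta_V$ extends analytically to $\{\Re s>-1/M(|\Im s|)\}\setminus\{0\}$. For every $\alpha\in(0,1]$ there is $c>0$ such that all $\alpha$-H\"older functions $f,g$ on $\Lambda$ satisfy
\[
 \rho_{f,g}(t)=O\bigl(\Mlog^{-1}(ct)^{-c}\bigr),\qquad t\to\infty,
\]
where $\Mlog(R)=M(R)\log(e\vee R)$.
\end{thm}

Here are some examples, with $M(R)$ specified for large $R$.
\begin{itemize}
 \item[(a)] $M(R)=\log R/\log\log R$ gives the rate $\exp(-c\sqrt{t\log t})$.
 \item[(b)] $M(R)=(\log R)^\beta$ with $\beta\ge1$ gives $\exp(-ct^{1/(1+\beta)})$.
 \item[(c)] $M(R)=R^\beta$ gives $t^{-c}$.
\end{itemize}
Under (G) the hypothesis holds with an $M$ as in (a), so Theorem \ref{thm:intro}(i) follows. Theorem \ref{thm:intro}(ii) shows that widening the region in (a) to a full strip does not improve the order of the exponent.

\subsection{Transfer operators}
We use the following standard facts. See \cite{Bo73,BoRu75} and \cite[Chapters 1--4, 9]{PaPo90} for (S1) and (S3), and \cite{Po86,Ha90} and \cite[Chapters 9, 10]{PaPo90} for (S2).

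(S1) There are a mixing two-sided subshift of finite type $\Sigma$, a H\"older map $\pi:\Sigma\to\Lambda$, and H\"older functions $r>0$ and $\psi$ on $\Sigma$ with the following properties. Both $r$ and $\psi$ depend only on $(x_j)_{j\ge0}$. We have $\phi_{r(x)}\pi(x)=\pi(\sigma x)$, and $\sum_{\sigma y=x}e^{\psi(y)}=1$ on the one-sided shift $\Sigma^+$. The function $\psi$ is cohomologous to $\int_0^{r(x)}(V(\phi_u\pi x)-P)\,du$. If $\nu$ is its equilibrium state and $\bar r=\int r\,d\nu$, then $\mu$ is the image of $\bar r^{-1}d\nu\,du$ on $\{0\le u<r(x)\}$ under $(x,u)\mapsto\phi_u\pi(x)$. Moreover $e^{\psi_m(x)}\le C\nu[w]$ for words $w$ of length $m$ and $x\in[w]$.

Fix $\theta\in(0,1)$ so close to $1$ that $r$, $\psi$ and the lifts of $\alpha$-H\"older observables are Lipschitz for the usual metric $d_\theta$. For $F:\Sigma^+\to\C$ let $|F|_\theta$ be the least constant such that $|F(x)-F(x')|\le|F|_\theta\,\theta^n$ whenever $x$ and $x'$ share their first $n\ge1$ symbols. Let $\F$ be the Banach space with norm $\|F\|=|F|_\infty+|F|_\theta$, and put
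\[
 \Lop_sF(x)=\sum_{\sigma y=x}e^{\psi(y)-sr(y)}F(y).
\]

(S2) There is $\ep_0>0$ such that $1/\zeta_V$ extends analytically to $\Re s>-\ep_0$, where it vanishes exactly at those $s$ for which $1-\Lop_s$ is not invertible on $\F$.

(S3) Near $0$ the function $(1-\Lop_s)^{-1}$ has a simple pole, with residue $F\mapsto\bar r^{-1}\int F\,d\nu$.

\subsection{An a priori bound}
The next proposition supplies the function $K$.

\begin{prp}\label{prp:apriori}
There are $\eta_0,R_0,C>0$ with the following property. Let $R\ge R_0$ and $0<\eta\le\eta_0$. Suppose that $1-\Lop_s$ is invertible whenever $\Re s\ge-3\eta$ and $\frac12\le|\Im s|\le R+1$. Then
\[
 \|(1-\Lop_s)^{-1}\|\le(R/\eta)^C\exp\bigl(CR^{C\eta}\bigr)\quad\text{for }|\Re s|\le\eta,\ 1\le|\Im s|\le R.
\]
\end{prp}

\begin{proof}
Let $m=\lceil4\log R/|\log\theta|\rceil$, so that $\theta^m\le R^{-4}$, and put $\kappa=\kappa(s)=\sup|e^{-sr_m}|$. Choose $\eta_0\le1/16$ so small that $\exp(7\eta_0m\max r)\le R$ for large $R$. We work in the region $\Re s\ge-7\eta_0$, $|s|\le2R$, where $\kappa\le R$.

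\emph{Step 1: reduction to a matrix.} Let $v,w$ denote admissible words of length $m$, and let $\langle F\rangle_w$ be the $\nu$-average of $F$ over $[w]$. Put
\[
 \Pi F=\sum_w\langle F\rangle_w1_{[w]},\qquad E=\Lop_s^m(1-\Pi).
\]
If $x,x'$ share their first $n\ge1$ symbols, then $wx$ is admissible if and only if $wx'$ is, and the values of $\psi_m-sr_m$ at these two points differ by at most $CR\theta^n$. Together with (S1) this gives
\begin{equation}\label{eq:cyl}
 |\Lop_s^m1_{[w]}|_\infty\le C\kappa\,\nu[w],\qquad\|\Lop_s^m1_{[w]}\|\le CR\kappa\,\nu[w].
\end{equation}
In the same way $\|\Lop_s^j\|\le CR^2$ for $j\le m$. The function $(1-\Pi)F$ is bounded by $\theta^m|F|_\theta$, and its values at $wx$ and $wx'$ differ by at most $\theta^{m+n}|F|_\theta$. Hence
\[
 \|E\|\le CR\kappa\theta^m\le CR^{-2}\le\tfrac12 .
\]
By \eqref{eq:cyl} and the Neumann series, $h_w=(1-E)^{-1}\Lop_s^m1_{[w]}$ satisfies
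\[
 |h_w|_\infty\le C_1\kappa\,\nu[w],\qquad\|h_w\|\le CR\kappa\,\nu[w].
\]
It is essential that the first bound contains no factor $R$. The equation $(1-\Lop_s^m)F=G$ is equivalent to
\begin{equation}\label{eq:solve}
 F=(1-E)^{-1}G+\sum_w\langle F\rangle_wh_w .
\end{equation}
Averaging \eqref{eq:solve} over the cylinders yields a linear system for the numbers $\langle F\rangle_w$. Its matrix is $1-B$, where
\[
 B_{vw}=\langle h_w\rangle_v,\qquad|B_{vw}|\le C_1\kappa\,\nu[w].
\]

\emph{Step 2: the determinant.} The function $D(s)=\det(1-B(s))$ is analytic. We regard $B$ as an integral operator on the probability space of words, with kernel bounded by $y=C_1\kappa$. Fredholm's expansions of the determinant and of the first minor, combined with Hadamard's inequality (see \cite{Sm58}), give
\[
 |D-1|\le\sum_{j\ge1}\frac{j^{j/2}y^j}{j!},\qquad
 |\operatorname{adj}(1-B)_{vw}-D\delta_{vw}|\le\nu[w]\sum_{j\ge0}\frac{(j+1)^{(j+1)/2}y^{j+1}}{j!}.
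\]
Both series are at most $\exp(C(1+\kappa^2))$. Since $\sum_w\nu[w]=1$, the same kind of bound holds for the norm of $\operatorname{adj}(1-B)$ on $\ell^\infty$. If $D(s)\ne0$ we can solve \eqref{eq:solve}. Using $(1-\Lop_s)^{-1}=\sum_{j<m}\Lop_s^j(1-\Lop_s^m)^{-1}$ we obtain
\begin{equation}\label{eq:D}
 |D(s)|\le e^{C(1+\kappa^2)},\qquad|D(s)|\,\|(1-\Lop_s)^{-1}\|\le R^Ce^{C(1+\kappa^2)}.
\end{equation}
For $\Re s\ge0$ we have $\kappa\le\exp(-m\Re s\min r)$. Thus there is a constant $C_2$ such that
\begin{equation}\label{eq:Dlow}
 |D(s)|\ge\tfrac12\quad\text{for }\Re s\ge\eta_1:=C_2/m.
\end{equation}
We take $R_0$ so large that $\eta_1\le\eta_0$.

\emph{Step 3: removing the zeros of $D$.} The determinant may vanish at points where $1-\Lop_s$ is invertible, so \eqref{eq:D} cannot be used directly. Fix $s$ as in the statement and let $\tau=\Im s$.

First let $\eta\ge\eta_1$. Consider the closed disc with centre $s_0=\eta+i\tau$ and radius $4\eta$. On it the resolvent is analytic by hypothesis, and $\kappa\le CR^{C\eta}$. By \eqref{eq:D} there is $U=CR^{C\eta}$ such that $U-\log|D|\ge0$ and
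\[
 \log\|(1-\Lop_z)^{-1}\|\le C\log R+U-\log|D(z)|
\]
on the disc. The left-hand side is subharmonic in $z$. By Jensen's inequality and \eqref{eq:Dlow}, the mean of $U-\log|D|$ over the boundary circle is at most $U+\log2$. Since $|s-s_0|\le2\eta$, the Poisson kernel at $s$ is at most $3$. Hence $\log\|(1-\Lop_s)^{-1}\|\le C\log R+3(U+\log2)$, as required.

Now let $\eta<\eta_1$ and $s_0=\eta_1+i\tau$. For $|z-s_0|\le8\eta_1$ we have $\kappa\le C$, and so $|D|\le C$. By \eqref{eq:Dlow} and Jensen's formula, $D$ has $J\le C$ zeros $z_1,\dots,z_J$ with $|z_j-s_0|\le6\eta_1$. Dividing them out and applying Harnack's inequality gives
\[
 |D(z)|\ge c\prod_{j\le J}\frac{|z-z_j|}{\eta_1}\quad\text{for }|z-s_0|\le4\eta_1.
\]
Some circle about $s$ with radius in $[\eta,2\eta]$ has distance at least $\eta/(2J+2)$ from all $z_j$. On this circle \eqref{eq:D} bounds the resolvent by $(R/\eta)^C$. The resolvent is analytic inside the circle, and the maximum principle finishes the proof.
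\end{proof}

\subsection{The Tauberian argument}
We need a version of the contour argument of \cite{St17} at a fixed height $R$, with the dependence on $K$ made explicit. After the choice of $\eta$ our $K$ will be a power of $R$. A Gaussian can therefore replace the double exponential factor used in that paper. Put $\Gamma_R(t)=\sqrt{R/4\pi}\,e^{-Rt^2/4}$.

\begin{lem}\label{lem:taub}
Let $R\ge1$, $0<\eta\le1$ and $a\in\C$. Let $q:\R\to\C$ be bounded, measurable and zero on a left half-line, and put $\hat q(s)=\int_\R e^{-st}q(t)\,dt$ for $\Re s>0$. Suppose that $\hat q(s)-a/s$ extends analytically to a neighbourhood of $Q=\{|\Re s|\le\eta,\ |\Im s|\le R\}$, and that $|\hat q|\le K$ on $\partial Q$ and on the line $\Re s=\eta$. Then, with an absolute constant $C$,
\[
 |q*\Gamma_R(t)-a|\le CK\bigl(\sqrt R\,e^{-\eta t}+e^{\eta t-R}\bigr),\qquad t\ge0.
\]
\end{lem}

\begin{proof}
By Fourier inversion $q*\Gamma_R(t)=\frac1{2\pi i}\int_{\Re s=\eta}\hat q(s)e^{st+s^2/R}\,ds$. Replace the right side of $Q$ by its other three sides, collecting the residue $a$. On the new contour $|e^{s^2/R}|\le e^{1-(\Im s)^2/R}$. The left side of $Q$ gives the first error term, and the part with $|\Im s|\ge R$ gives the second.
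\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $R$ be large and $\eta=\ep/M(R+1)$, with $\ep\in(0,1/3)$ fixed. Then $\eta\to0$ as $R\to\infty$. By (S2) the hypothesis of Proposition \ref{prp:apriori} holds. By \eqref{eq:M} we have $\eta^{-1}\le R^C$, and we can choose $\ep$ so small that the quantity $R^{C\eta}$ in the proposition is at most $\log R$. For $|\Im s|\le1$ we use (S2), (S3) and compactness. It follows that $0$ is the only pole of $(1-\Lop_s)^{-1}$ in $Q$ and that
\begin{equation}\label{eq:poly}
 \|(1-\Lop_s)^{-1}\|\le R^C\quad\text{on }\partial Q.
\end{equation}

\emph{Lifting the observables.} The map $T(x,u)=(\sigma x,u-r(x))$ on $\Sigma\times\R$ preserves $d\nu\,du$ and does not change the point $\phi_u\pi(x)$. Let $H$ be smooth and non-decreasing, with $H=0$ on $(-\infty,0]$ and $H=1$ on $[1,\infty)$. Put
\[
 f_0(x,u)=\bigl(H(u)-H(u-r(x))\bigr)f(\phi_u\pi x),
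\]
and define $g_0$ likewise. These functions have compact support and are Lipschitz in $x$, uniformly in $u$. By telescoping, $\sum_{n\in\Z}f_0\circ T^n(x,u)=f(\phi_u\pi x)$. Hence $\int f\cdot(g\circ\phi_t)\,d\mu=\beta_t(f_0,g_0)$, where
\begin{equation}\label{eq:corr}
 \beta_t(f_0,g_0)=\frac1{\bar r}\sum_{n\in\Z}\iint f_0(x,u)\,g_0\bigl(\sigma^nx,u+t-r_n(x)\bigr)\,du\,d\nu(x).
\end{equation}
For each $(x,u,t)$ only boundedly many $n$ contribute. Moreover $\beta_t$ does not change when both arguments are composed with $T$.

Let $p=\lceil\log R\rceil$. Define $f^{(p)}$ by replacing, in $f_0(x,u)$, the coordinates $x_j$ with $j<-p$ by an admissible past that depends only on $x_{-p}$. Then $|f^{(p)}-f_0|\le C\theta^p$. The function $f_1=f^{(p)}\circ T^p$ depends only on $u$ and $(x_j)_{j\ge0}$, and it is supported in $|u|\le Cp$. Define $g_1$ likewise. Uniformly in $t$,
\[
 \beta_t(f_1,g_1)=\beta_t(f_0,g_0)+O(\theta^p).
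\]
Let $q(t)$ be the part with $n\ge0$ of the sum $\beta_t(f_1,g_1)$. It is bounded independently of $R$, vanishes for $t<-Cp$, and equals $\beta_t(f_1,g_1)$ for $t>Cp$.

\emph{The Laplace transform.} Put $F_s=\int e^{su}f_1(\cdot,u)\,du$ and $G_s=\int e^{-su}g_1(\cdot,u)\,du$. For $\Re s>0$,
\[
 \hat q(s)=\frac1{\bar r}\sum_{n\ge0}\int F_s\,(G_s\circ\sigma^n)\,e^{-sr_n}\,d\nu=\frac1{\bar r}\int\bigl((1-\Lop_s)^{-1}F_s\bigr)\,G_s\,d\nu .
\]
Since $F_s(x)=e^{sr_p(x)}\int e^{su}f^{(p)}(\sigma^px,u)\,du$, and similarly for $G_s$, we have on $Q$
\[
 \|F_s\|+|G_s|_\infty\le C(1+|s|)e^{Cp}\le R^C.
\]
On the line $\Re s=\eta$ we have directly $|\hat q|\le Ce^{Cp\eta}/\eta\le R^C$. By \eqref{eq:poly} and (S3), Lemma \ref{lem:taub} applies with $K=R^{C_3}$, for some constant $C_3$, and with
\[
 a=\bar r^{-2}\int F_0\,d\nu\int G_0\,d\nu=\int f\,d\mu\int g\,d\mu+O(\theta^p).
\]

\emph{Conclusion.} Given a large $t$, choose $R$ by $\ep t=(C_3+2)\Mlog(R+1)$. Then $\eta t=(C_3+2)\log(R+1)$, and the lemma gives $q*\Gamma_R(t)=a+O(R^{-1})$. As $M$ is unbounded, $t>Cp+2$ for large $t$. The mass of $\Gamma_R$ outside $[-2,2]$ is $O(e^{-R})$. Therefore $\rho_{f,g}*\Gamma_R(t)=O(R^{-1}+\theta^p)$. Finally $\rho_{f,g}$ is uniformly $\alpha$-H\"older, so $\rho_{f,g}-\rho_{f,g}*\Gamma_R=O(R^{-\alpha/2})$. Altogether $\rho_{f,g}(t)=O(R^{-c})$, which is the claim.
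\end{proof}


\section{Optimality of Theorem \ref{thm:main}}\label{sec:opt}

We prove the following more precise form of Theorem \ref{thm:intro}(ii).

\begin{thm}\label{thm:opt}
Let $\omega:\R_+\to(0,\infty)$ be non-decreasing and unbounded. There is a $C^\infty$ Axiom A flow on a closed three-manifold, whose non-wandering set consists of two closed orbits and a weak-mixing basic set $\Lambda$ of entropy $h>0$, with the following properties.
\begin{itemize}
 \item[(a)] For some $\delta>0$ the function $\zeta(s)=\prod_{\gamma\subset\Lambda}(1-e^{-s\lambda(\gamma)})^{-1}$ is analytic and non-zero in $\Re s>h-\delta$, apart from a simple pole at $h$. In this half-plane $\zeta'/\zeta=O(|\Im s|^{1/2})$ as $|\Im s|\to\infty$.
 \item[(b)] There are $f,g\in C^\infty$ such that, for the measure of maximal entropy,
 \[
  \limsup_{t\to\infty}\,|\rho_{f,g}(t)|\,e^{\omega(t)\sqrt{t\log t}}=\infty.
 \]
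\end{itemize}
\end{thm}

The idea is as follows. The roof function is given by an expansion in base $8$ whose digits cause cancellation at all large frequencies. For a sparse sequence of $k$ we suppress the digits just after the $k$-th while a certain counter is running. During this time there is no cancellation at frequency $2\pi8^k$, and the counter can run for a time of about $k^2/\log k$. But it must stop eventually, and when it does we force an almost perfect cancellation. A periodic orbit which starts the counter also stops it, so the zeta function does not see the transient. A correlation function does.

\subsection{The roof function}
Let $\Sigma$ be the full two-sided shift on the alphabet $\{0,1\}^5$. We write its points as $z=(x,y,a,b,v)$, with five binary sequences, and call the elements of $\Z$ \emph{sites}. Let $j_0$ be a large absolute constant, to be fixed below. We choose even integers $k_1<k_2<\cdots$ and put
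\[
 L_i=\lceil\log k_i\rceil,\quad\ell_i=\lceil k_i/i\rceil,\quad m_i=\lfloor2^{-i-5}\ell_i/L_i\rfloor,\quad p_i=iL_i .
\]
Taking each $k_i$ large enough in turn, we may assume that $k_1\ge100\vee2j_0$ and
\begin{equation}\label{eq:par}
\begin{gathered}
 k_{i+1}>4k_i,\qquad\ell_{i+1}\ge2\ell_i,\qquad m_i\ge2,\qquad p_i\le\ell_i/2,\\
 \log\ell_i\ge L_i/2,\qquad\omega(\ell_i)\ge2^i.
\end{gathered}
\end{equation}
The \emph{window} of stage $i$ is $I_i=\Z\cap(k_i,k_i+L_i]$. The following notions of stage $i$ depend only on $v$ and are equivariant under the shift. We drop the index $i$ from the parameters.

\begin{itemize}
 \item A \emph{marker} is a site $n$ with $v_n=1$ and $v_{n+1}=\dots=v_{n+p}=0$.
 \item A \emph{block} is an interval $[n,n')$, where $n<n'$ are consecutive markers and $\ell<n'-n\le\ell+m$. A site is \emph{silent} if it lies in a block.
 \item The \emph{successor} of a block $[n,n')$ is the block which starts at $n'$ and has length $n'-n+1$, if there is such a block. A block without a successor is \emph{terminal}.
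 \item In each terminal block, the first $3Lm$ sites which are not switches of an earlier stage are the \emph{switches} of stage $i$. In a fixed order we give them the \emph{weights} $8^{-k}2^{-l-1}$, $0\le l<3L$, using each weight $m$ times.
\end{itemize}

There is enough room for the switches. Indeed, $3L_im_i\le2^{-i-3}\ell_i$. An interval of length $d\ge\ell_i$ meets at most $3d/\ell_{i'}$ blocks of a stage $i'<i$. It therefore contains at most $\sum_{i'\ge1}3\cdot2^{-i'-3}d=3d/8$ earlier switches.

Passing repeatedly to successors leads from any block to a terminal block, and each terminal block is reached from at most $m$ blocks. By induction on $i$, the $v_n$ with $|n|\le5\ell_i$ determine whether the site $0$ is silent or a switch of stage $i$, and they determine its weight.

Let $\chi_j(z)=0$ if, for some $i$, we have $j\in I_i$ and the site $0$ is silent at stage $i$. Otherwise let $\chi_j(z)=1$. Write each integer $j\ge1$ as $j=q(j)^2+l(j)$ with $0\le l(j)\le2q(j)$, and define
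\[
 U(z)=\sum_{j\ge j_0}8^{-j}\chi_j(z)\,a_{q(j)}\,b_{l(j)} .
\]
Let $W(z)$ be the weight of the site $0$ if it is a switch of some stage, and $W(z)=0$ otherwise. The roof function is
\begin{equation}\label{eq:roof}
 r(z)=1+x_0U(z)+y_0W(z).
\end{equation}
Note that $U$ and $W$ do not depend on $x$ or $y$, and that $1\le r\le1+2\cdot8^{-j_0}$.

\subsection{The flow}
Let $\Phi$ be the fifth iterate of Smale's linear horseshoe diffeomorphism of $S^2$. It satisfies Axiom A. Its non-wandering set consists of a sink, a source, and a set on which $\Phi$ is conjugate to $\sigma:\Sigma\to\Sigma$. We identify the last set with $\Sigma$.

Distinct cylinders defined by the coordinates in $[-N,N]$ are at least $e^{-CN}$ apart, for $N\ge1$. By mollification, a function $\Sigma\to[0,1]$ which depends only on these coordinates extends to a smooth function $S^2\to[0,1]$ with
\begin{equation}\label{eq:ext}
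 C^d\text{-norm at most }C_de^{CdN}\quad\text{for every }d.
\end{equation}
The $j$-th term of $x_0U$ has size at most $8^{-j}$ and depends on the coordinates in $[-N,N]$ with $N=o(j)$. The contribution of stage $i$ to $y_0W$ has size at most $8^{-k_i}$ and depends on those with $N=5\ell_i=o(k_i)$. Extending term by term, we see that $r$ extends to a $C^\infty$ function $r\ge1$ on $S^2$.

Let $\phi_t$ be the suspension flow of $\Phi$ under this function. It is a $C^\infty$ Axiom A flow. Its non-wandering set consists of two closed orbits and the suspension $\Lambda$ of $\Sigma$. The entropy $h$ is the number for which $-hr$ has pressure zero, so
\begin{equation}\label{eq:h}
 \frac{\log32}{1+2\cdot8^{-j_0}}\le h\le\log32 .
\end{equation}

\subsection{The zeta function}
For $\Re s>h$ we have $\log\zeta(s)=\sum_{N\ge1}Z_N(s)/N$, where $Z_N(s)=\sum_{\sigma^Nz=z}e^{-sr_N(z)}$. Summing over $x$ and $y$ gives
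\begin{equation}\label{eq:ZN}
 Z_N(s)=32^Ne^{-sN}\;\mathbb E\prod_{n=0}^{N-1}\frac{1+e^{-sU(\sigma^nz)}}2\cdot\frac{1+e^{-sW(\sigma^nz)}}2 ,
\end{equation}
where $\mathbb E$ is the average over all $N$-periodic $a,b,v$. In this subsection $0\le\Re s\le4$ and, by symmetry, $\vartheta:=\Im s/2\pi>0$. Every factor in the product in \eqref{eq:ZN} has modulus at most $1$.

\begin{lem}\label{lem:digit}
There is an absolute constant $c_0\in(0,1/4]$ such that the following holds if $j_0$ is large enough. Let $v$ be $N$-periodic, let $j\ge j_0$, and let $S\subset\{0,\dots,N-1\}$ have at least $N/2$ elements. Suppose that $\ep:=\dist{\vartheta8^{-j}}\ge2^{-9}$ and that for all $n\in S$
\begin{equation}\label{eq:tail}
 \chi_j(\sigma^nz)=1,\qquad\sum_{j'>j}\chi_{j'}(\sigma^nz)\dist{\vartheta8^{-j'}}\le\ep/5 .
\end{equation}
Then the average over all $N$-periodic $a,b$ satisfies
\[
 \mathbb E_{a,b}\prod_{n=0}^{N-1}\Bigl|\frac{1+e^{-sU(\sigma^nz)}}2\Bigr|\le e^{-c_0(N-4\sqrt j)}.
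\]
\end{lem}

\begin{proof}
Let $q=q(j)$, $l=l(j)$ and $S'=S\cap[0,N-1-2q]$, so that $|S'|\ge N/2-2\sqrt j$. For $n\in S'$ let $\Theta_n$ be the sum of the terms with index $j'\le j$ in the series for $\vartheta U(\sigma^nz)$. We can write
\[
 \Theta_n=a_{n+q}\Delta_n+\Theta_n',\qquad\Delta_n=b_{n+l}\,\vartheta8^{-j}+\Delta_n' .
\]
Here $\Theta_n'$ depends only on $b$ and $a_n,\dots,a_{n+q-1}$, and $\Delta'_n$ depends only on $b_n,\dots,b_{n+l-1}$. Since $n\in S'$, no index wraps around the period.

Call $n\in S'$ \emph{active} if $\dist{\Delta_n}\ge\ep/2$, and \emph{good} if moreover $\dist{\Theta_n}\ge\ep/4$. Given $b_0,\dots,b_{n+l-1}$, at least one of the two values of $b_{n+l}$ makes $n$ active. If $n$ is active, then given $b$ and $a_0,\dots,a_{n+q-1}$, at least one of the two values of $a_{n+q}$ makes $n$ good.

For good $n$, \eqref{eq:tail} gives $\dist{\vartheta U(\sigma^nz)}\ge\ep/20\ge2^{-14}$. Moreover
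\[
 \tfrac12|1+e^{-sU}|\le|\cos(\pi\vartheta U)|+2U .
\]
So if $j_0$ is large, the $n$-th factor is at most $\rho_0=(1+\cos(2^{-14}\pi))/2$ for good $n$. Put $\rho_1=(1+\rho_0)/2$ and $\rho_2=(1+\rho_1)/2$. Successive conditioning on $a_0,a_1,\dots$, and then on $b_0,b_1,\dots$, yields
\[
 \mathbb E_a\,\rho_0^{\#\{\text{good }n\}}\le\rho_1^{\#\{\text{active }n\}},\qquad
 \mathbb E_b\,\rho_1^{\#\{\text{active }n\}}\le\rho_2^{|S'|}.
\]
The lemma follows with $e^{-2c_0}=\rho_2$.
\end{proof}

We now fix $j_0$ so that the lemma applies and, by \eqref{eq:h}, so that $h\ge\log32-c_0/4$.

\begin{prp}\label{prp:ZN}
Let $\vartheta\ge8^{j_0}$, and let $J$ be the largest integer with $\vartheta8^{-J}\ge2^{-9}$. Then
\[
 |Z_N(s)|\le32^Ne^{-N\Re s}\,e^{-c_0(N-4\sqrt J)}\quad\text{for all }N\ge1.
\]
\end{prp}

\begin{proof}
We fix an $N$-periodic $v$ and bound the average over $a,b$ in \eqref{eq:ZN}. We have $J\ge j_0$ and $2^{-9}\le\vartheta8^{-J}<2^{-6}$. Hence the inequality in \eqref{eq:tail} holds for $j=J$ at every site. If $\chi_J(\sigma^nz)=1$ for at least half of the residues $n$ modulo $N$, Lemma \ref{lem:digit} applies with $j=J$ and we are done.

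Otherwise $J\in I_i$ for some $i$, and the set $S$ of residues which are silent at stage $i$ has at least $N/2$ elements. We drop the index $i$. Then $8^{k-2}\le\vartheta<8^{k+L-2}$. Write
\[
 \vartheta=d\,8^k+\beta,\qquad d\in\Z,\quad0\le d<8^L,\quad|\beta|\le8^k/2 .
\]

\emph{Case 1: $|\beta|>8^{k/2}$.} Let $j$ be the largest integer $j\le k$ with $|\beta|8^{-j}>1/16$. Then $k/2\le j\le k<J$, so $j\ge j_0$ and $j$ lies in no window. Also
\[
 \ep=\dist{\vartheta8^{-j}}=|\beta|8^{-j}\in(1/16,1/2].
\]
At a silent site the digits in $I_i$ are absent. So for $n\in S$ the sum in \eqref{eq:tail} is at most
\[
 \sum_{j<j'\le k}|\beta|8^{-j'}+\sum_{j'>J}\vartheta8^{-j'}\le\frac\ep7+\frac1{448}\le\frac\ep5 .
\]
Lemma \ref{lem:digit} applies again.

\emph{Case 2: $|\beta|\le8^{k/2}$.} Now $d\ne0$, so $d$ is an odd multiple of $2^l$ for some $0\le l<3L$. At a switch of weight $W=8^{-k}2^{-l-1}$ we have $\vartheta W\in\frac12+\Z+\beta W$. Since $k\ge100$,
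\[
 \tfrac12|1+e^{-sW}|\le\tfrac12(4+2\pi|\beta|)W\le e^{-k}.
\]
Blocks have length at most $2\ell$, so there are at least $N/4\ell$ blocks per period. Hence there are at least $N/4\ell m$ terminal blocks per period. Each contains $m$ switches of the above weight. Thus the product of the factors involving $W$ in \eqref{eq:ZN} has modulus at most
\[
 e^{-kN/4\ell}\le e^{-N/4}\le e^{-c_0N}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:opt}(a)]
By Proposition \ref{prp:ZN}, the series for $\log\zeta$ converges locally uniformly for $\log32-c_0/2\le\Re s\le4$ and $|\Im s|\ge2\pi8^{j_0}$. Since $J=O(\log|\Im s|)$, its sum is $O(e^{4c_0\sqrt J})=O(|\Im s|^{1/2})$. This region contains all points with $h-c_0/4\le\Re s\le4$ and $|\Im s|$ large. For $\Re s\ge3.5>\log32$ the function $\log\zeta$ is bounded. Cauchy's estimate now gives the bound on $\zeta'/\zeta$ for $\Re s\ge h-c_0/8$ and $|\Im s|$ large.

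If the flow on $\Lambda$ were not weak-mixing, all periods would lie in a discrete subgroup of $\R$. Then $\zeta$ would have an imaginary period, and its singularity at $h$ would contradict the bound just proved. So the flow is weak-mixing. By \cite[Chapter 6]{PaPo90}, $\zeta$ is then analytic and non-zero in a neighbourhood of $\{\Re s\ge h\}$, apart from a simple pole at $h$. Compactness takes care of bounded $|\Im s|$.
\end{proof}

\subsection{Slow mixing}
Let $\nu$ be the equilibrium state of $-hr$ on $\Sigma$. The measure of maximal entropy is $\mu=\bar r^{-1}d\nu\,du$. We use two standard properties of Gibbs measures on a full shift \cite{Ru78}. First, for all words $w,w'$,
\begin{equation}\label{eq:gibbs}
 C^{-1}\nu[w]\,\nu[w']\le\nu[ww']\le C\nu[w]\,\nu[w'].
\end{equation}
Second, the conditional probabilities of $\nu$ are given by the Dobrushin--Lanford--Ruelle equations. By \eqref{eq:roof} this means that, given all other coordinates of $z$, the probabilities of $y_n=1$ and $y_n=0$ are in the ratio
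\begin{equation}\label{eq:dlr}
 e^{-hW(\sigma^nz)}:1 .
\end{equation}

Let $i$ be large. We drop this index again, and all constants below are independent of it. With blocks of stage $i$, define
\begin{align*}
 \mathcal A&=\{z:[0,\ell+1)\text{ is a block}\},\qquad\mathcal B=\{z:[0,\ell+m)\text{ is a block}\},\\
 \mathcal E&=\{z:\text{blocks of lengths }\ell+1,\dots,\ell+m\text{ follow one another from the site }0\}.
\end{align*}
On $\mathcal E$ the last of these blocks starts at $T=\sum_{j=1}^{m-1}(\ell+j)$. We have
\begin{equation}\label{eq:T}
 (m-1)\ell+1\le T\le k^2 .
\end{equation}

\begin{lem}\label{lem:prob}
For large $i$ we have $\nu(\mathcal E)\ge e^{-k}$.
\end{lem}

\begin{proof}
By \eqref{eq:gibbs} there is $c_1>0$ such that, after any word, each symbol has conditional probability at least $c_1$. So the probability that $v$ shows the word $10^p$ at a given place lies between $c_1^{p+1}$ and $(1-c_1)^p$. Since $p\ge i\log k$, an interval of length at most $2\ell$ contains this word with probability at most $2k^{1-c_1i}\le1/2$.

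Suppose that $v$, read from the site $0$, shows $m+1$ copies of $10^p$, separated by words of lengths $\ell+j-p-1$, $1\le j\le m$, none of which contains $10^p$. Then $z\in\mathcal E$. Summing \eqref{eq:gibbs} over all choices gives
\[
 \nu(\mathcal E)\ge\bigl(c_1^{p+1}/2C^2\bigr)^{m+1}\ge e^{-C'pm}.
\]
Finally $pm\le2^{-i-5}i\ell\le2^{-i-4}k$.
\end{proof}

\begin{prp}\label{prp:lower}
For all large $i$ there are smooth functions $f_i,g_i$ and a time $t_i\in[T-1,2T]$ such that
\[
 |\rho_{f_i,g_i}(t_i)|\ge e^{-2k_i},\qquad\|f_i\|_{C^d}+\|g_i\|_{C^d}\le C_de^{Cdk_i}\quad\text{for every }d.
\]
\end{prp}

\begin{proof}
Let $\tau=2\pi8^k$, and fix $\varphi\in C_c^\infty(0,1)$ with $\varphi\ge0$ and $\int\varphi=1$. In the flow box $S^2\times(0,1)$ put
\[
 f_i(z,u)=1_{\mathcal A}(z)\varphi(u)e^{i\tau u},\qquad g_i(z,u)=1_{\mathcal B}(z)\varphi(u)e^{-i\tau u},
\]
where the $i$ in the exponents is the imaginary unit and the indicator functions are extended to $S^2$ as in \eqref{eq:ext}. The bounds on the norms follow, and both functions have mean $O(8^{-k})$. The function $\Psi(t)=\int\varphi(u)\varphi(u+t)\,du$ is smooth, is supported in $(-1,1)$ and has integral $1$. As in \eqref{eq:corr}, for $t\ge1$,
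\begin{equation}\label{eq:sum}
 \bar r\,e^{i\tau t}\int f_i\cdot(g_i\circ\phi_t)\,d\mu=\sum_{0\le N\le t+1}\int_{\mathcal A\cap\sigma^{-N}\mathcal B}e^{i\tau r_N}\,\Psi(t-r_N)\,d\nu .
\end{equation}

Let $z\in\mathcal A\cap\sigma^{-N}\mathcal B$, and follow the successors of $[0,\ell+1)$ up to a terminal block. If this block is not contained in $[0,N)$, then $N$ lies in one of the blocks of the chain. As $[N,N+\ell+m)$ is a block, it must be the $m$-th one. So there are two possibilities, and $v$ decides which one holds:
\begin{itemize}
 \item[(1)] $[0,N)$ contains the terminal block of the chain;
 \item[(2)] $N=T$ and $z\in\mathcal E$.
\end{itemize}

In case (1) let $n=n(v)\in[0,N)$ be the first switch of weight $8^{-k}/2$ in that block. Changing $y_n$ from $0$ to $1$ increases $r_N$ by exactly $8^{-k}/2$. This reverses the sign of $e^{i\tau r_N}$ and changes $\Psi(t-r_N)$ by $O(8^{-k})$. By \eqref{eq:dlr} both values of $y_n$ have conditional probability $\frac12+O(8^{-k})$. So case (1) contributes $O(8^{-k})$ to each term of \eqref{eq:sum}. For $t\in[T-1,2T]$ we obtain
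\begin{equation}\label{eq:mainterm}
 \bar r\,e^{i\tau t}\rho_{f_i,g_i}(t)=\int_{\mathcal E}e^{i\tau r_T}\,\Psi(t-r_T)\,d\nu+O(k^28^{-k}).
\end{equation}

On $\mathcal E$ each site $n\in[0,T)$ is silent at stage $i$ and is not a switch of stage $i$. The digits $j\le k$ and the weights of earlier stages contribute multiples of $8^{-k}$ to $r(\sigma^nz)$. The digits in $I_i$ are absent. The remaining digits and the weights of later stages contribute at most $2\cdot8^{-k-L}$. Hence the distance from $\tau r_T$ to $2\pi\Z$ is at most
\[
 4\pi T8^{-L}\le4\pi k^{2-\log8},
\]
which tends to $0$ because $\log8>2$. Thus $\Re e^{i\tau r_T}\ge1/2$ on $\mathcal E$ for large $i$.

Since $T\le r_T\le2T-1$, the integral of $\Psi(t-r_T)$ over $t\in[T-1,2T]$ equals $1$. We integrate \eqref{eq:mainterm} over this interval and use Lemma \ref{lem:prob}. This gives a time $t_i$ with
\[
 |\rho_{f_i,g_i}(t_i)|\ge ck^{-2}e^{-k}-Ck^28^{-k}\ge e^{-2k}.\qedhere
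\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:opt}(b)]
By \eqref{eq:T} and \eqref{eq:par} we have $t_i\ge\ell_i$ and
\[
 t_i\ge m_i\ell_i/2\ge2^{-i-7}\frac{k_i^2}{i^2L_i},\qquad\log t_i\ge L_i/2,\qquad\omega(t_i)\ge2^i .
\]
Therefore $A_i:=\omega(t_i)\sqrt{t_i\log t_i}$ satisfies $A_i/k_i\ge2^{i/2-4}/i\to\infty$.

Suppose that (b) fails. Then the continuous bilinear forms $(f,g)\mapsto e^{A_i}\rho_{f,g}(t_i)$ on the Fr\'echet space $C^\infty$ are pointwise bounded. By the Banach--Steinhaus theorem there are $d$ and $C$ such that
\[
 |\rho_{f,g}(t_i)|\le Ce^{-A_i}\|f\|_{C^d}\|g\|_{C^d}\quad\text{for all }f,g\text{ and all large }i.
\]
For $f=f_i$ and $g=g_i$, Proposition \ref{prp:lower} gives $A_i=O(k_i)$, a contradiction.
\end{proof}

\begin{rem}
By bilinearity, $f$ and $g$ in (b) may be taken real-valued. By \cite{Po85,Ru87}, part (a) implies that the Fourier transform of $\rho_{f,g}$ extends analytically to a strip. If $\omega(t)=o(\sqrt{t/\log t})$, then part (b) shows that the extension is too large at infinity for the Paley--Wiener theorem to apply.
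\end{rem}


\section{Application to the prime orbit theorem}\label{sec:app}

Exponential mixing and exponential error terms in orbit counting are usually deduced from the same estimates on transfer operators; see \cite{Do98a,PoSh98,GLP13}. Our examples show that the second property does not imply the first. Let $\pi(T)$ be the number of prime closed orbits of period at most $T$.

\begin{cor}
There is a $C^\infty$ Axiom A flow on a closed three-manifold, with entropy $h>0$, such that for some $\delta'>0$
\[
 \pi(T)=\operatorname{li}(e^{hT})+O\bigl(e^{(h-\delta')T}\bigr),
\]
and whose measure of maximal entropy is mixing, but not exponentially mixing for $C^\infty$ observables.
\end{cor}

\begin{proof}
Take the flow of Theorem \ref{thm:opt} with $\omega(t)=\log(e+t)$. It is mixing by Theorem \ref{thm:intro}(i), and not exponentially mixing by Theorem \ref{thm:opt}(b). The count follows by the classical argument, as in \cite{PoSh98}. The two closed orbits outside $\Lambda$ can be ignored.

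Let $\Theta(X)$ be the sum of $\lambda(\gamma)$ over all $\gamma\subset\Lambda$ and $j\ge1$ with $e^{j\lambda(\gamma)}\le X$. Fix $0<\delta_1<\min\{\delta,h\}$. By Theorem \ref{thm:opt}(a) we may shift the contour in Perron's formula to $\Re s=h-\delta_1$, which gives
\[
 \int_1^X\Theta(Y)\,dY=\frac1{2\pi i}\int_{\Re s=4}-\frac{\zeta'(s)}{\zeta(s)}\,\frac{X^{s+1}\,ds}{s(s+1)}=\frac{X^{h+1}}{h(h+1)}+O(X^{h+1-\delta_1}).
\]
As $\Theta$ is non-decreasing, taking differences with step $X^{1-\delta_1/2}$ yields $\Theta(X)=X^h/h+O(X^{h-\delta_1/2})$. The terms with $j\ge2$ contribute $O(X^{h/2}\log X)$. Partial summation now gives the claim with $\delta'=\delta_1/2$.
\end{proof}


\end{document}
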